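\documentclass[a4paper,11pt]{article}

\usepackage{latexsym}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\eps{\epsilon}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\begin{document}

\title{Critical exponents of the Vlasov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Vlasov equation on the circle with an attractive interaction, including the Hamiltonian Mean Field model and the gravitational Vlasov--Poisson system. A small field $h$ is applied to a stationary state with magnetization $m$ and stability margin $\tau$, both small. We prove that the response of the magnetization under the nonlinear dynamics, averaged over any sufficiently long time interval, is comparable to $h/(\tau_++m^{1/2}+h^{1/3})$. For thermal states, this establishes the critical exponents $\gamma_+=1$, $\gamma_-=1/4$ and $\delta=3/2$ predicted by Ogawa, Patelli and Yamaguchi. We also show that, near the critical temperature, the amplitude threshold for nonlinear Landau damping of the Maxwellian is of the order of the square of the linear damping rate. The proofs combine conservation laws, an identity for time averages, and a bootstrap on the Volterra equation for the density.
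\end{abstract}

{\small
\noindent
2020 \textit{Mathematics Subject Classification:} 35Q83, 82C27, 35B35, 45D05

\noindent
\textit{Keywords:} Vlasov equation, HMF model, Critical exponents, Nonlinear response, Landau damping
}

\section{Introduction}
Particles with a long-range attraction provide one of the simplest examples of a phase transition. In the basic setting, $N$ particles move on the circle according to the Hamiltonian
\[
\sum_{i=1}^N\frac{v_i^2}{2}-\frac1{2N}\sum_{i,j=1}^NW(x_i-x_j)-h\sum_{i=1}^N\cos x_i,
\]
where $h$ is an external field. When $W$ is a cosine, this is the Hamiltonian Mean Field (HMF) model \cite{AR95}. When $W$ is the Green function of the Laplacian, the system describes self-gravitating sheets. We refer to \cite{CDR09} for a review.

The order parameter is the magnetization $M$, namely the first Fourier coefficient of the spatial density. Its behavior near the critical temperature $T_c$ is summarized by the exponents in
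\[
M|_{h=0}\sim (T_c-T)_+^{\beta},\qquad \partial_hM|_{h=0}\sim|T-T_c|^{-\gamma_\pm},\qquad M|_{T=T_c}\sim h^{1/\delta},
\]
where $\pm$ is the sign of $T-T_c$. Equilibrium statistical mechanics gives the mean field values $\beta=\frac12$, $\gamma_\pm=1$ and $\delta=3$.

However, the time needed to reach equilibrium diverges with $N$. In the limit $N\to\infty$, an isolated system obeys the Vlasov equation, and its response to a field appears to follow other laws. Simulations of the gravitational case gave $\delta\approx1.54$ \cite{IVR05}. For the HMF model, Ogawa, Patelli and Yamaguchi \cite{OPY14} obtained $\gamma_-=\frac14$ from the formal linear response theory of \cite{OY12,PGNR12}. Ogawa and Yamaguchi then predicted $\delta=\frac32$ \cite{OY14}, and argued that $\delta=\frac32$ and $\gamma_-=\beta/2$ hold for a large class of stationary states \cite{OY15}. Their derivation postulates that the solution relaxes to a stationary state, given by an approximate formula. The same power $\frac32$ enters the recent phenomenological theory of critical fluctuations in \cite{YB26}.

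As far as we know, these predictions had not been proved for the nonlinear equation. They concern the limit $t\to+\infty$ at fixed $h$, and the field creates trapped particles and a separatrix. The theorems on nonlinear Landau damping \cite{BMM16,FR16,GNR21,MV11} deal with homogeneous states, and the result of \cite{FHR21} on inhomogeneous states is linear. Orbital stability of magnetized HMF states is proved in \cite{LLM17}, but stability alone gives neither the size of the response near $T_c$ nor a lower bound on it.

Here we establish the predicted exponents for time averages of the magnetization, without any assumption on the long-time behavior of the solution. They all follow from one two-sided estimate, which is uniform near the critical point and holds for general interactions and general decreasing profiles. We also prove that linear response theory gives the exact susceptibility, even though $t\to+\infty$ is taken before $h\to0$.

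The same analysis bears on a second question, namely how large a perturbation can be and still be Landau damped. O'Neil's comparison of the bounce frequency with the linear damping rate $\gamma_L$ \cite{O65} suggests a threshold of order $\gamma_L^2$. Whether larger perturbations survive forever has been debated in the plasma literature \cite{I97,LD98,M97}. Small undamped waves exist in spaces of low regularity \cite{LZ11}, but this does not locate the threshold for analytic data. For attractive interactions near $T_c$, we prove that all analytic perturbations of the Maxwellian of size $c\gamma_L^2$ are damped, while a sinusoidal perturbation of size $C\gamma_L^2$ persists for all times.

Our upper bounds rest on the energy--Casimir method \cite{GR99}, written in terms of the potential and supplemented by the conservation of level sets, as in \cite{LLM17,LMR12}. The additional observation is that a single Casimir makes a change $u$ of the potential cost $u^2\sqrt{m+|u|}$, which dominates the nonlinear terms of the free energy. The lower bounds come from a virial-type identity, which shows that, on average, only slow particles can sustain a departure from the thermodynamic response. For damping, we use the scheme of \cite{FR16,FGG16,MV11}, a weighted estimate on a Volterra equation followed by a bootstrap, with analytic weights similar to those of \cite{GNR21}. To reach the optimal size, we rescale these weights and work with $L^1$ norms in time and frequency.

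Section 2 introduces the equation and Section 3 states the results. Section 4 derives the estimate given by the conservation laws. Section 5 treats time averages and completes the proofs on the response. Section 6 deals with the damping threshold.

\section{The Vlasov equation in an external field}
Let $\T^1=\R/2\pi\Z$, with the measure $dx$ normalized to have total mass $1$. The symbol $\|\cdot\|$ denotes the $L^2$ norm on $\T^1$ or on $\T^1\times\R$. We consider
\begin{equation}
\partial_tf+v\partial_xf-\partial_x\phi\,\partial_vf=0,\qquad \phi=-W\ast\rho-h\cos x,\qquad \rho=\int_\R f\,dv.
\label{VLASOV}
\end{equation}
The interaction $W(x)=\sum_{k\neq0}w_ke^{ikx}$ is even and fixed, and we assume that
\begin{equation}
W'\ \text{has bounded variation},\qquad w_1=1,\qquad 0\leq w_k\leq w_*<1\quad\text{for}\ k\geq2.
\label{CONDW}
\end{equation}
In particular $w_k\leq Ck^{-2}$. The HMF model corresponds to $W=2\cos x$, and the gravitational Vlasov--Poisson system to $w_k=k^{-2}$.

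All initial data will be continuous and nonnegative, with $(1+v^4)f$ bounded. Since $W'$ is bounded, so is the force. Hence $\rho$ is bounded on finite time intervals, and the force is Lipschitz because $W''$ is a measure. The method of characteristics then gives a unique global solution. It is transported by a measure preserving flow, and it conserves the energy
\begin{equation}
\iint\frac{v^2}2f\,dxdv-\frac12\int\rho\,W\ast\rho\,dx-h\int\rho\cos x\,dx.
\label{ENERGY}
\end{equation}
By uniqueness, the symmetry $f(x,v)=f(-x,-v)$ is preserved. The magnetization and its average over a time interval $I\subset\R^+$ are
\[
M(t)=2\int\rho(t,x)\cos x\,dx,\qquad \langle M\rangle_I=\frac1{|I|}\int_IM(t)dt.
\]

Fix $\Lambda\geq1$. We call {\em profile} a nonnegative, nonincreasing function $F\in C^2([-1,+\infty))$ such that
\begin{equation}
F(e)+|F'(e)|+|F''(e)|\leq\frac{\Lambda}{1+e^2},\ \forall e\geq-1,\qquad\text{and}\qquad F'(0)\leq-\frac1\Lambda.
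\label{CONDF}
\end{equation}
To a profile, we associate
\[
n(y)=\int_\R F\left(\tfrac{v^2}2+y\right)dv\qquad\text{and}\qquad\tau=1+n'(0).
\]
The homogeneous state $F(v^2/2)$ is linearly stable for $\tau>0$ and unstable for $\tau<0$. By a {\em stationary state}, we mean a function
\[
f_0=F(E_0),\qquad E_0=\frac{v^2}2+\phi_0(x),\qquad \phi_0=-W\ast n(\phi_0),
\]
with $\phi_0$ even. We denote its magnetization by $m$, so that the first harmonic of $\phi_0$ is $-m\cos x$. We always take $m\geq0$, that is, the state is aligned with the field.

Unless otherwise stated, positive constants $c,C$ and the constants in $O(\cdot)$ only depend on $W$ and $\Lambda$.

\section{Main results}
\subsection{Nonlinear response near the critical point}
Our main statement describes the solution issued from a stationary state when the field is switched on at time $0$. We write $\tau_+=\max\{\tau,0\}$.

\begin{Thm}
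There exist $\kappa,c,C>0$ with the following property. Let $f_0$ be a stationary state with $|\tau|\leq\kappa$ and $\|\phi_0\|_\infty\leq\kappa$, and assume that $m>0$ or $\tau\geq0$. Let $0<h\leq\kappa$ and
\[
\nu=\tau_++m^{1/2}+h^{1/3}.
\]
Then the solution of \eqref{VLASOV} with initial condition $f_0$ satisfies
\begin{equation}
-\frac h2\leq M(t)-m\leq C\,\frac h\nu,\ \forall t\geq0,
\label{UPPER}
\end{equation}
and, for every interval $I\subset\R^+$ of length $|I|\geq C/\nu$,
\begin{equation}
\langle M\rangle_I-m\geq c\,\frac h\nu.
\label{LOWER}
\end{equation}
\label{MAINRES}
\end{Thm}

The proof is in section \ref{S-MAIN}. Some remarks are in order.
\begin{itemize}
\item For every critical profile ($\tau=m=0$), the response is of order $h^{2/3}$. Thus $\delta=\frac32$.
\item On a branch of states with $m$ of order $|T-T_c|^\beta$, the theorem gives $\gamma_-=\beta/2$, and so Widom's relation $\gamma_-=\beta(\delta-1)$. This is the universality proposed in \cite{OY15}.
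\item No thermodynamic stability is assumed. Subcritical and tricritical branches are covered.
\item We do not prove that $M(t)$ has a limit, and we do not determine the prefactor of $h^{2/3}$.
\end{itemize}

Away from the critical point, the prefactor of the response can be identified. For a continuous function $\psi$ on $\T^1$, define its average over the level set $\{E_0=e\}$, and the associated density, by
\[
\Pi\psi(e)=\frac{\int_{\phi_0<e}\psi\,(e-\phi_0)^{-1/2}dx}{\int_{\phi_0<e}(e-\phi_0)^{-1/2}dx},\qquad
L\psi(x)=\int_\R|F'(E_0)|\left(\psi(x)-\Pi\psi(E_0)\right)dv.
\]
Let $\Pi_{\rm p}$ be the same average for the pendulum potential $-\cos x$, and let
\[
J=\iint\left[(\Pi_{\rm p}\cos)\left(\tfrac{v^2}2-\cos x\right)\right]^2dxdv\in(0,+\infty).
\]

\begin{Pro}
If $\kappa$ is small enough, the following holds. Let $f_0$ be as in Theorem \ref{MAINRES}, with $F'<0$ everywhere, and assume that $m>0$ or $\tau>0$. Then the equation
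\begin{equation}
\psi=\cos x+W\ast L\psi
\label{LINRESP}
\end{equation}
has a unique even continuous solution $\psi_*$, and
\[
\frac{\langle M\rangle_I-m}{h}\longrightarrow\chi:=2\int\psi_*\cos x\,dx-1
\]
as $h\to0$ and $|I|\to+\infty$, with no relation imposed between $h$ and $I$. Moreover,
\[
\chi=\frac{1-\tau}\tau\quad\text{if}\ m=0,\qquad\qquad \chi\sim\frac{1}{2J|F'(0)|\sqrt m}\quad\text{as}\ m\to0^+.
\]
\label{SUSCEPT}
\end{Pro}
For the HMF model, $\chi$ is the susceptibility computed formally in \cite{OPY14,OY12,PGNR12}. What is new is that it governs the nonlinear dynamics over infinite times. This is proved in section \ref{S-SUSCEPT}.

\subsection{Thermal states and the threshold of Landau damping}
Thermal states of unit mass correspond to
\[
F(e)=\frac{e^{-e/T}}{Z\sqrt{2\pi T}},\qquad Z=\int e^{-\phi_0/T}dx.
\]
The homogeneous one is the Maxwellian $\mu(v)=(2\pi T)^{-1/2}e^{-v^2/2T}$, for which $\tau=1-\frac1T$. Hence $T_c=1$. At this temperature, a branch of even magnetized states bifurcates from a simple eigenvalue. Insert $-\phi_0/T=a_1\cos x+a_2\cos2x+O(a_1^3)$, with $a_2=O(a_1^2)$, in the stationary equation. The first two harmonics give
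\[
Ta_1=a_1-\frac{a_1^3}8+\frac{a_1a_2}2+O(a_1^4),\qquad Ta_2=w_2\left(a_2+\frac{a_1^2}4\right)+O(a_1^3).
\]
If $w_2<\frac12$, as in both examples, the branch therefore lies in $T<1$, and
\[
m(T)^2\sim\frac{8(1-w_2)}{1-2w_2}\,(1-T).
\]
Set $m(T)=0$ for $T\geq1$. Theorem \ref{MAINRES} then has the following immediate consequence.

\begin{Cor}
Assume that $w_2<\frac12$, and that $|T-1|$ and $h>0$ are small. Start from the Maxwellian if $T\geq1$, and from the magnetized thermal state if $T<1$. Then both the lower and the upper limit of $\langle M\rangle_{[0,t]}-m(T)$ as $t\to+\infty$ lie between two constant multiples of
\[
\frac{h}{(T-1)_++(1-T)_+^{1/4}+h^{1/3}}.
\]
In particular, $\gamma_+=1$, $\gamma_-=\frac14$ and $\delta=\frac32$.
\label{EXPONENTS}
\end{Cor}
For comparison, the denominator given by equilibrium statistical mechanics is $|T-1|+h^{2/3}$.

We finally turn to perturbations of the Maxwellian without external field. For small $\tau>0$, the linear damping rate is $\gamma_L\sim\sqrt{2/\pi}\,\tau$, see Lemma \ref{RESOLVENT}. We use the Fourier transform $\widehat g_k(\xi)=\iint g\,e^{-ikx-i\xi v}dxdv$.

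\begin{Thm}
Let $h=0$. There exist $\kappa,c,C>0$ such that the following holds whenever $0<\tau=1-\frac1T\leq\kappa$.

\noindent
{\rm (i)} If $f(0)=\mu+g^{\rm in}$ with $\sup_{k,\xi}e^{|k|+|\xi|}|\widehat g^{\rm in}_k(\xi)|\leq c\tau^2$, then
\[
\left\|\rho(t)-{\textstyle\int}\rho\,dx\right\|_\infty=O(e^{-\tau t/8})\quad\text{as}\ t\to+\infty,
\]
with a constant that depends on the solution, and $f(t,x+tv,v)$ converges uniformly.

\noindent
{\rm (ii)} If $f(0)=\mu(v)(1+\eps\cos x)$ with $C\tau^2\leq\eps\leq\kappa$, then $\frac\eps2\leq M(t)\leq\frac{3\eps}2$ for all $t\geq0$.
\label{THRESHOLD}
\end{Thm}
Statement (i) applies to the datum in (ii) when $\eps/\tau^2$ is small. In this regime, the optimal smallness constant in the theorem of Mouhot and Villani \cite{MV11} is therefore of order $\gamma_L^2$. The proof of (ii) uses that the interaction is attractive, and it does not extend to plasmas.

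\section{Estimates from the conservation laws}
\subsection{Shape of the stationary states}
For an even function $\psi$ on $\T^1$, let $\psi_\perp$ be its component orthogonal to $\cos x$.

\begin{Lem}
If $|\tau|$ and $\|\phi_0\|_\infty$ are small enough, a stationary state satisfies $\|\phi_0+m\cos x\|_{C^2}\leq Cm^2$. If $m>0$, then $|\tau|\leq Cm$ and $\phi_0'>0$ on $(0,\pi)$.
\label{SHAPE}
\end{Lem}
{\sl Proof.} Taylor's formula for $n$ gives
\[
\phi_0=(1-\tau)W\ast\phi_0+W\ast q,\qquad\|q\|_\infty\leq C\|\phi_0\|_\infty^2.
\]
For $|k|\geq2$ we have $1-(1-\tau)w_k\geq c$, and $\sum w_k$ is finite. Hence $\|\phi_{0\perp}\|_\infty\leq C\|\phi_0\|_\infty^2$. It follows that $\|\phi_0\|_\infty\leq2m$, and then $\|\phi_{0\perp}\|_\infty\leq Cm^2$. The $C^2$ bound results from $\phi_{0\perp}=W\ast((1-\tau)\phi_{0\perp}+q_\perp)$, since $W''$ is a finite measure. The first harmonic of the equation gives $\tau m=O(m^2)$. Finally, $\phi_0'/m$ vanishes at $0$ and $\pi$ and is $C^1$-close to $\sin x$. \hfill $\Box$

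\subsection{The main estimate}
In view of Theorem \ref{THRESHOLD}, we allow initial data that are only approximately stationary. Let $f(0)=f_0=F(E_0)$, $E_0=\frac{v^2}2+\phi_0$, where $\phi_0$ is any even function such that, for some $m\geq0$,
\begin{equation}
\|\phi_0+m\cos x\|_{C^1}\leq C_0m^2\qquad\text{and}\qquad\tau\geq-C_0m.
\label{APPROX}
\end{equation}
Here $C_0$ is a constant which, in both applications, only depends on $W$ and $\Lambda$. Let $\rho_0=n(\phi_0)$. The failure of stationarity is measured by
\[
\eta=\phi_0+W\ast\rho_0+h\cos x=\eta_1\cos x+\eta_\perp.
\]
At time $t$, let $\sigma=\rho-\rho_0$ and
\[
\psi=\phi_0-\phi=W\ast\sigma+\eta=u\cos x+\psi_\perp,\qquad p=\|\psi_\perp\|_{H^1}.
\]
The functions $u$ and $p$ are continuous in time, and
\begin{equation}
u(t)=M(t)-M(0)+\eta_1.
\label{DEFU}
\end{equation}
We compare $f$ with the profile evaluated at the current particle energy, and set
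\[
E=\frac{v^2}2+\phi(t,x),\qquad r=f-F(E).
\]

\begin{Pro}
There exists $\kappa_0>0$ such that, at every time at which $|\tau|+m+|u|+p\leq\kappa_0$ and $u\geq-m/2$, we have
\begin{equation}
c\left(\|r\|^2+p^2+\left(\tau_++\sqrt{m+|u|}\right)u^2\right)\leq2u\eta_1-\eta_1^2+C\|\eta_\perp\|_{H^1}^2.
\label{KEY}
\end{equation}
\label{COERCIVE}
\end{Pro}
The proof relies on two lemmas, both stated under the assumptions of the Proposition. We write $\ell=m+|u|$. The first lemma contains the thermodynamic information.

\begin{Lem}
We have $c\left(\|r\|^2+p^2\right)+\tau u^2\leq2u\eta_1-\eta_1^2+C\|\eta_\perp\|_{H^1}^2+C\ell u^2$.
\label{THERMO}
\end{Lem}
{\sl Proof of the Lemma.} Write $f=F(e)$, where $e(t,x,v)$ is the function $E_0$ transported by the flow. Let $\Psi(y)=\int_y^{+\infty}F$ and
\[
D=\iint\left(\Psi(E)-\Psi(e)+F(e)(E-e)\right)dxdv.
\]
Since $F$ is nonincreasing and $|F'|\leq\Lambda$, the integrand satisfies
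\[
\int_e^E(F(e)-F(y))\,dy\geq\frac1\Lambda\int_e^E(F(e)-F(y))|F'(y)|\,dy=\frac{r^2}{2\Lambda}.
\]
Thus $D\geq\|r\|^2/2\Lambda$.

The integral of $\Psi(e)+eF(e)$ is conserved. Therefore
\[
D=\iint\left(\Psi(E)-\Psi(E_0)\right)dxdv+\iint\left(Ef-E_0f_0\right)dxdv.
\]
The first term equals $\int\!\int_0^{\psi}n(\phi_0-y)\,dydx$. By the conservation of \eqref{ENERGY},
\[
\iint\frac{v^2}2(f-f_0)\,dxdv=\int(\eta-\phi_0)\sigma\,dx+\frac12\int\sigma\,W\ast\sigma\,dx.
\]
Moreover, $\phi\rho-\phi_0\rho_0=(\phi_0-\eta-W\ast\sigma)\sigma-\psi\rho_0$. Adding these contributions, we obtain
\begin{equation}
D=\int\!\int_0^\psi\left(n(\phi_0-y)-n(\phi_0)\right)dydx-\frac12\int\sigma\,W\ast\sigma\,dx.
\label{IDENTITY}
\end{equation}

Let $Q=\sum_{|k|\geq2}w_k|\sigma_k|^2$, where $\sigma_k$ are the Fourier coefficients of $\sigma$. The last integral in \eqref{IDENTITY} equals $\frac12(u-\eta_1)^2+Q$. We expand the first one using $n'(0)=\tau-1$ and $\|\psi\|_\infty\leq|u|+Cp$, and get
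\[
4D=(1-\tau)u^2-(u-\eta_1)^2+2\left((1-\tau)\|\psi_\perp\|^2-Q\right)+O\left((\ell+p)(u^2+p^2)\right).
\]
By \eqref{CONDW}, we have $\|\psi_\perp\|\leq\sqrt{w_*Q}+\|\eta_\perp\|$ and $p\leq C\sqrt Q+\|\eta_\perp\|_{H^1}$. Since $w_*<1$ and $|\tau|$ is small, this gives
\[
(1-\tau)\|\psi_\perp\|^2-Q\leq-cp^2+C\|\eta_\perp\|_{H^1}^2.
\]
In the error term, $(\ell+p)p^2$ is absorbed by $cp^2$ for small $\kappa_0$. So is $pu^2$, up to a term $Cu^4\leq C\ell u^2$. \hfill $\Box$

The second lemma is responsible for the non-classical exponents. The state $F(E_0-u\cos x)$ does not have the same mass above the level $F(0)$ as the initial state, so the solution must keep away from it.

\begin{Lem}
We have $\|r\|^2+p^2\geq c\sqrt\ell\,u^2$.
\label{CASIMIR}
\end{Lem}
{\sl Proof of the Lemma.} For $s$ between $0$ and $u$, let
\[
f^s=F(E_0-s\cos x),\qquad\Gamma(s)=\iint(f^s-F(0))_+\,dxdv.
\]
We have $F(e)>F(0)$ if and only if $e<0$. Hence
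\[
\Gamma'(s)=\int j(s\cos x-\phi_0)\cos x\,dx,
\]
where
\[
j(y)=\int_{v^2<2y}\left|F'\left(\tfrac{v^2}2-y\right)\right|dv=2|F'(0)|\sqrt{2y_+}+O(y_+^{3/2}).
\]
By \eqref{APPROX}, $s\cos x-\phi_0=(m+s)\cos x+O(m^2)$, and $m+s\geq m/2$. It follows that
\[
\Gamma'(s)=2|F'(0)|\sqrt{2(m+s)}\int(\cos x)_+^{3/2}dx+O\left(m+(m+s)^{3/2}\right)\geq c\sqrt{m+s}.
\]
After integration,
\begin{equation}
|\Gamma(u)-\Gamma(0)|\geq c|u|\sqrt\ell.
\label{GAMMA}
\end{equation}

On the other hand, the flow preserves the measure, so that $\Gamma(0)=\iint(f-F(0))_+dxdv$. For the same reason, the set $\{f>F(0)\}$ has the measure of $\{E_0<0\}$, which is at most $C\sqrt m$. The set $\{f^u>F(0)\}$ has measure at most $C\sqrt\ell$. The Cauchy--Schwarz inequality on the union of these two sets gives
\[
|\Gamma(u)-\Gamma(0)|\leq C\ell^{1/4}\|f-f^u\|\leq C\ell^{1/4}\left(\|r\|+p\right),
\]
where we used $F(E)=F(E_0-u\cos x-\psi_\perp)$ and \eqref{CONDF}. It remains to compare with \eqref{GAMMA}. \hfill $\Box$

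\noindent
{\sl Proof of Proposition \ref{COERCIVE}.} By \eqref{APPROX}, we may replace $\tau$ by $\tau_+$ in Lemma \ref{THERMO}, at the cost of increasing the constant in front of $\ell u^2$. By Lemma \ref{CASIMIR}, half of the term $c(\|r\|^2+p^2)$ bounds a multiple of $\sqrt\ell\,u^2$. The latter absorbs $C\ell u^2$ when $\kappa_0$ is small. \hfill $\Box$

\section{Time averages, proof of Theorem \ref{MAINRES}}
The conservation laws do not force the magnetization to grow. For this, we use the equation itself. Let $\Theta(x,v)$ be a $C^1$ function such that $\Theta$, $v\partial_x\Theta$ and $\partial_v\Theta$ are bounded. The divergence free vector field $v\partial_x-\partial_x\phi\,\partial_v$ annihilates $F(E)$. Hence
\begin{equation}
\frac d{dt}\iint(f-f_0)\Theta\,dxdv=\iint r\left(v\partial_x\Theta-\partial_x\phi\,\partial_v\Theta\right)dxdv.
\label{VIRIAL}
\end{equation}
If $\Theta$ is odd in $v$, the integral on the left hand side equals $\iint r\,\Theta\,dxdv$.

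\subsection{Proof of Theorem \ref{MAINRES}}\label{S-MAIN}
By Lemma \ref{SHAPE}, condition \eqref{APPROX} holds. We have $\eta=h\cos x$ and $u=M-m+h$, with $u(0)=h$ and $p(0)=0$.

As long as the assumptions of Proposition \ref{COERCIVE} are satisfied, the right hand side of \eqref{KEY}, which is $2uh-h^2$, is nonnegative. Thus $u\geq h/2$. The same inequality gives $(\tau_++\sqrt m+\sqrt u)\,u\leq Ch$, and in particular $u\leq Ch^{2/3}$. Altogether,
\begin{equation}
\frac h2\leq u\leq C\frac h\nu,\qquad\|r\|^2+p^2\leq Chu.
\label{APRIORI}
\end{equation}
For small $\kappa$, these bounds imply the assumptions of the Proposition with strict inequalities. By continuity, they hold for all $t\geq0$, and \eqref{UPPER} is proved. Since $h\leq\nu^3$ and $m\leq\nu^2$, they also imply
\begin{equation}
p\leq Cu,\qquad m+u+\|\partial_x\phi\|\leq C\nu^2.
\label{FORCE}
\end{equation}

We turn to the lower bound. The density of $r$ is $\sigma-(n(\phi_0-\psi)-n(\phi_0))$. Its first harmonic is therefore
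\[
2\iint r\cos x\,dxdv=(u-h)-(1-\tau)u+O\left((m+u)u\right).
\]
Together with \eqref{FORCE}, this yields
\begin{equation}
h\leq C\nu u-2\iint r\cos x\,dxdv.
\label{BALANCE}
\end{equation}
To estimate the time average of the last term, we apply \eqref{VIRIAL} with
\[
\Theta=\frac{v\sin x}{v^2+\nu^2},\qquad v\partial_x\Theta=\cos x-\frac{\nu^2\cos x}{v^2+\nu^2}.
\]
Uniformly in $x$, the $L^2(dv)$ norms of $\Theta$, of $\partial_v\Theta$ and of $\nu^2/(v^2+\nu^2)$ are bounded by $C\nu^{-1/2}$, $C\nu^{-3/2}$ and $C\nu^{1/2}$ respectively. By \eqref{FORCE}, we get
\[
\left|\iint r\cos x\,dxdv-\frac d{dt}\iint r\,\Theta\,dxdv\right|\leq C\nu^{1/2}\|r\|\leq C\sqrt{\nu hu}.
\]
By \eqref{APRIORI}, we also have $\left|\iint r\,\Theta\,dxdv\right|\leq Ch/\nu$. We now average \eqref{BALANCE} over $I$, use the concavity of the square root and divide by $h$. This gives
\[
1\leq Cy+C\sqrt y+\frac C{\nu|I|},\qquad\text{where}\quad y=\frac{\nu\langle u\rangle_I}h.
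\]
If $\nu|I|\geq2C$, then $y\geq c$. Finally, $\langle M\rangle_I-m=\langle u\rangle_I-h\geq(c-\nu)h/\nu$, and $\nu\leq c/2$ for small $\kappa$. \hfill $\Box$

\subsection{Proof of Proposition \ref{SUSCEPT}}\label{S-SUSCEPT}
\subsubsection{The linear equation}
Consider $\psi=z\cos x+W\ast L\psi$ with $z\in\R$. Any even solution has zero mean, and we write it $\psi=\psi_1\cos x+\psi_\perp$. If $m=0$, then $\phi_0=0$ and $L\psi=(1-\tau)\psi$. The only solution is $\psi=z\tau^{-1}\cos x$.

Assume that $m>0$, and let $P\psi=\int|F'(E_0)|\Pi\psi(E_0)dv$, so that $L\psi=-n'(\phi_0)\psi-P\psi$. By Lemma \ref{SHAPE}, $-n'(\phi_0)=1+O(m)$. For $e\geq4m$, the normalized weight in the definition of $\Pi\psi(e)$ is $1+O(m/e)$. Hence every $\psi$ of zero mean satisfies
\begin{equation}
|\Pi\psi(E_0)|\leq C\min\left\{1,\frac m{v^2}\right\}\|\psi\|_\infty,\qquad\|P\psi\|_\infty\leq C\sqrt m\,\|\psi\|_\infty.
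\label{PIBOUND}
\end{equation}
As in Lemma \ref{SHAPE}, the modes $|k|\geq2$ of the equation give $\|\psi_\perp\|_\infty\leq C\sqrt m\,|\psi_1|$. The first harmonic then reads
\[
\left(2\int\cos x\,P\cos\,dx+O(m)\right)\psi_1=z.
\]
Now $\int\cos x\,P\cos\,dx=\iint|F'(E_0)|(\Pi\cos(E_0))^2dxdv$. Rescale $v$ by $\sqrt m$ in this integral. Since $\phi_0/m\to-\cos x$ in $C^2$ as $m\to0$, the averages converge to those of the pendulum at every noncritical energy. By \eqref{PIBOUND} and dominated convergence, the integral is equivalent to $J|F'(0)|\sqrt m$.

For small $m$, we conclude that $z=0$ forces $\psi=0$. The operator $\psi\mapsto W\ast L\psi$ is compact on even continuous functions, so \eqref{LINRESP} has a unique solution. The case $z=1$ gives the stated behavior of $\chi=\psi_1-1$.

\subsubsection{Convergence of the averages}
In this part, constants may depend on $f_0$. By \eqref{APRIORI}, $\|r\|+\|\psi\|_{H^1}\leq Ch$ at all times. Consequently,
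\begin{equation}
f-f_0=r+|F'(E_0)|\psi+O(h^2)\quad\text{in}\ L^1\cap L^2,\qquad\|f-f_0\|\leq Ch.
\label{EXPAND}
\end{equation}
Take any sequence of pairs $(h,I)$ with $h\to0$ and $|I|\to+\infty$. Along a subsequence, $\langle r\rangle_I/h$ converges weakly in $L^2$ to some $\bar r$, and $\langle\psi\rangle_I/h$ converges uniformly to some even $\bar\psi$. By \eqref{DEFU}, it suffices to prove that $\bar\psi$ solves \eqref{LINRESP}.

First, average \eqref{VIRIAL} over $I$ for a compactly supported $\Theta$, and divide by $h$. The left hand side is $O(1/|I|)$, and replacing $\phi$ by $\phi_0$ costs $O(h)$. Thus $v\partial_x\bar r-\phi_0'\partial_v\bar r=0$, and $\bar r$ is constant along almost every orbit of the Hamiltonian $E_0$. By Lemma \ref{SHAPE}, a regular level set of $E_0$ consists of one orbit, or of two orbits exchanged by $(x,v)\mapsto(-x,-v)$. Since $\bar r$ has this symmetry, it is a function of $E_0$.

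Second, let $G\in C^1_c((-1,+\infty))$. As $F'<0$, there is a $C^2$ function $B$, vanishing near $0$ and with bounded second derivative, such that $B'\circ F=G$. The conservation of $\iint B(f)dxdv$ implies
\[
\left|\iint G(E_0)(f-f_0)\,dxdv\right|\leq C\|f-f_0\|^2\leq Ch^2.
\]
By \eqref{EXPAND}, $\bar r+|F'(E_0)|\bar\psi$ is orthogonal to all such functions $G(E_0)$. Hence $\bar r=-|F'(E_0)|\Pi\bar\psi(E_0)$, which is integrable.

It remains to check that large velocities do not contribute to the density. Let $\vartheta$ be smooth and even, equal to $0$ near the origin and to $1$ outside $[-1,1]$. For $k\neq0$ and $V,|I|\geq1$, the choice $\Theta=e^{-ikx}\vartheta(v/V)/v$ in \eqref{VIRIAL} gives
\[
\left|\iint\frac{\langle r\rangle_I}h\,e^{-ikx}\vartheta(v/V)\,dxdv\right|\leq CV^{-1/2}.
\]
Weak convergence applies to the complementary part. Letting $V\to+\infty$ and using \eqref{EXPAND}, we find that $\langle\sigma_k\rangle_I/h$ converges to the $k$th Fourier coefficient of $L\bar\psi$ for every $k\neq0$. We can then pass to the limit in $\psi=h\cos x+W\ast\sigma$, which gives \eqref{LINRESP}. \hfill $\Box$

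\section{Bootstrap arguments, proof of Theorem \ref{THRESHOLD}}
\subsection{Persistence above the threshold}
The datum in statement (ii) is of the form $F(E_0)$, with $F(e)=(2\pi T)^{-1/2}e^{-e/T}$ and $\phi_0=-T\log(1+\eps\cos x)$. Condition \eqref{APPROX} holds with $m=T\eps$. Since $W\ast\rho_0=\eps\cos x$, we have
\[
|\eta_1|\leq C(\tau+\eps)\eps,\qquad\|\eta_\perp\|_{H^1}\leq C\eps^2.
\]
The inequalities $|u|<m/2$ and $p<\eps$ hold at time $0$, where $\psi=\eta$. As long as they hold, \eqref{KEY} gives $p^2+\sqrt\eps\,u^2\leq C(\tau+\eps)\eps|u|+C\eps^4$, and so
\[
|u|\leq C\left(\frac{\tau}{\sqrt\eps}+\sqrt\eps\right)\eps,\qquad p^2\leq C(\tau+\eps)\eps^2.
\]
When $\kappa$ and $\tau^2/\eps$ are small, this yields $|u|\leq\eps/4$ and $p\leq\eps/2$. By continuity, these bounds hold for all times. By \eqref{DEFU}, $|M(t)-\eps|\leq|u|+|\eta_1|\leq\eps/2$, and (ii) is proved.

\subsection{Volterra equation for the density}
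We now prove (i), and we let $\eps=\sup_{k,\xi}e^{|k|+|\xi|}|\widehat g^{\rm in}_k(\xi)|$. Let $g(t,x,v)=f(t,x+tv,v)-\mu(v)$. For $k\neq0$, the Fourier coefficients of the density are $\rho_k(t)=\widehat g_k(t,kt)$. With $\widehat\mu(\xi)=e^{-T\xi^2/2}$, equation \eqref{VLASOV} becomes $g=g^{\rm L}+g^{\rm N}$, where
\begin{align}
\widehat g^{\rm L}_k(t,\xi)&=\widehat g^{\rm in}_k(\xi)+kw_k\int_0^t\rho_k(s)(\xi-ks)\widehat\mu(\xi-ks)\,ds,\label{GL}\\
\widehat g^{\rm N}_k(t,\xi)&=\sum_{l\neq0}lw_l\int_0^t\rho_l(s)(\xi-ks)\widehat g_{k-l}(s,\xi-ls)\,ds.\label{GN}
\end{align}
Taking $\xi=kt$, we obtain
\begin{equation}
\rho_k(t)=S_k(t)+k^2w_k\int_0^t(t-s)\widehat\mu(k(t-s))\rho_k(s)\,ds,\qquad S_k(t)=\widehat g_k^{\rm in}(kt)+\widehat g^{\rm N}_k(t,kt).
\label{VOLTERRA}
\end{equation}
For $k=\pm1$, the kernel is $K(t)=te^{-Tt^2/2}$. The solution is $\rho_k=S_k+R\star S_k$, where $\star$ is the convolution on $\R^+$ and $R=K+K\star R$. Note that $R(0)=0$.

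\begin{Lem}
For small $\tau>0$, there is a rate $\gamma_L\sim\sqrt{2/\pi}\,\tau$ such that
\[
|R(t)|\leq Ce^{-\gamma_Lt},\qquad|R'(t)|\leq C\left(\tau e^{-\gamma_Lt}+e^{-ct}\right),\ \forall t\geq0.
\]
In particular, $\gamma_L\geq\frac34\tau$.
\label{RESOLVENT}
\end{Lem}
{\sl Proof.} The Laplace transform $\widetilde K$ is entire, and it is $O(|z|^{-2})$ in $\{\text{Re}\,z\geq-1\}$. For $T=1$, $K$ is a probability density. Hence the only zero of $1-\widetilde K$ in $\{\text{Re}\,z\geq0\}$ is $z=0$, and it is simple, with $\widetilde K'(0)=-\sqrt{\pi/2}$. By Rouch\'e's theorem, there is $c>0$ such that, for $T$ near $1$, $1-\widetilde K$ has exactly one zero in $\{\text{Re}\,z\geq-c\}$ and is bounded away from $0$ on the boundary line. This zero is real, and we call it $-\gamma_L$. Its asymptotic behavior follows from $1-\widetilde K(0)=\tau$.

The transform of $R-K$ is $\widetilde K^2/(1-\widetilde K)$, which is $O(|z|^{-4})$ at infinity. Moving the inversion contour to $\text{Re}\,z=-c$, we get
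\[
R(t)=K(t)-\frac{e^{-\gamma_Lt}}{\widetilde K'(-\gamma_L)}+O(e^{-ct}),
\]
with the same bound on the derivative of the remainder. \hfill $\Box$

\subsection{Weighted estimates}
We first argue as if all norms below were finite and regular in time. This is justified in section \ref{S-END}. Let
\[
\langle k,\xi\rangle=1+|k|+\tau|\xi|,\qquad A_j(t,k,\xi)=\langle k,\xi\rangle^je^{\lambda(t)\langle k,\xi\rangle},\qquad j\in\{1,2\},
\]
and define
\[
{\cal N}_j(g)=\sum_k\int_\R A_j(t,k,\xi)|\widehat g_k(t,\xi)|\,d\xi,\qquad b(t)=\frac{C_W}\tau\sum_{k\neq0}A_2(t,k,kt)|\rho_k(t)|,
\]
where $C_W=\sup_l|l|w_l$. The radius $\lambda$ is the solution of
\begin{equation}
\lambda'=-\frac\tau{32}(1+\tau t)^{-5/4}-b,\qquad\lambda(0)=\frac12.
\label{RADIUS}
\end{equation}
We work on an interval $[0,t_*]$ such that $\int_0^{t_*}b\leq\frac18$. There, $\lambda$ is decreasing and takes values in $[\frac14,\frac12]$. The weights $A_j(t,\cdot,\cdot)$ are submultiplicative, and
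\begin{equation}
A_2(t,k,\xi)\leq A_2(s,k,ks)\,(1+\tau|\xi-ks|)^2e^{\tau|\xi-ks|/2},\ \forall s\leq t.
\label{SHIFT}
\end{equation}
The echoes are controlled by the following inequality.

\begin{Lem}
For $k,l\neq0$ and $0\leq s\leq t\leq t_*$, we have
\[
\tau(t-s)A_2(t,k,kt)\leq CA_2(s,l,ls)A_1(s,k-l,kt-ls).
\]
\label{ECHO}
\end{Lem}
{\sl Proof.} Let $s'=1+\tau s$, $t'=1+\tau t$, $y=t'-s'$, and
\[
\alpha=\langle k,kt\rangle\geq|k|t',\qquad\alpha_1=\langle l,ls\rangle\geq s',\qquad\alpha_2=\langle k-l,kt-ls\rangle.
\]
Since $\alpha\leq\alpha_1+\alpha_2$, it suffices to bound
\[
U=\frac{y\,\alpha^2e^{-d\alpha}}{\alpha_1^2\,\alpha_2},\qquad\text{where}\quad d=\lambda(s)-\lambda(t)\geq\frac18\left(s'^{-1/4}-t'^{-1/4}\right).
\]
If $t'\geq2s'$, then $d\geq cs'^{-1/4}$, and $U\leq\alpha^3e^{-d\alpha}/s'^2\leq C$.

Assume that $t'<2s'$, so that $y<s'$ and $d\geq cys'^{-5/4}$. If $\alpha\leq2\alpha_2$, then $U\leq2y\alpha e^{-d\alpha}/s'^2\leq C$. Otherwise $\alpha\leq2\alpha_1$, and $U\leq4ye^{-d\alpha}/\alpha_2$. Observe that
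\[
\alpha_2=1+|k-l|+|ky+(k-l)\tau s|.
\]
If $k=l$, then $\alpha_2\geq y$ and $U\leq4$. If $k\neq l$, then $s'\leq\alpha_2+|k|y$. In this last case, either $\alpha_2\geq s'/2$ and $U\leq8$, or $|k|y\geq s'/2$, which gives $d\alpha\geq cs'^{3/4}$ and $U\leq4s'e^{-cs'^{3/4}}\leq C$. \hfill $\Box$

\begin{Pro}
There exists $b_0\in(0,\frac18]$, independent of $\tau$, such that $\int_0^{t_*}b\leq b_0$ implies
\[
\sup_{[0,t_*]}{\cal N}_1(g)\leq C\eps\qquad\text{and}\qquad\int_0^{t_*}b\leq C\frac\eps{\tau^2}.
\]
\label{BOOTSTRAP}
\end{Pro}
{\sl Proof.} For a function $q$ of time, write $[q]_k=\int_0^{t_*}A_2(t,k,kt)|q(t)|dt$, and let $X=\sum_{k\neq0}[S_k]_k$. We bound successively $\rho$, $g^{\rm L}$ and $g^{\rm N}$ in terms of $X$, and then $X$ itself.

$\bullet$ For $|k|\geq2$, the kernel in \eqref{VOLTERRA}, multiplied by the factor in \eqref{SHIFT}, has integral at most $w_*(1+C\tau)$, which is bounded away from $1$. Hence $[\rho_k]_k\leq C[S_k]_k$. For $k=\pm1$, let $q_k=R\star S_k$, so that $q_k(0)=0$ and $q_k'=R'\star S_k$. Lemma \ref{RESOLVENT} and \eqref{SHIFT} give
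\begin{equation}
\tau[q_k]_k+[q_k']_k+\sup_{[0,t_*]}A_2(t,k,kt)|q_k(t)|\leq C[S_k]_k.
\label{SLOW}
\end{equation}
In particular,
\begin{equation}
\int_0^{t_*}b\leq C\frac X{\tau^2}.
\label{BX}
\end{equation}

$\bullet$ We claim that
\begin{equation}
{\cal N}_2(g^{\rm L})\leq C(\eps+X).
\label{LINEAR}
\end{equation}
By \eqref{SHIFT} and the Gaussian decay of $\widehat\mu$, a function $q$ inserted in place of $\rho_k$ in \eqref{GL} contributes at most $C[q]_k$. This handles the modes $|k|\geq2$, as well as the part $S_k$ of $\rho_k$ for $k=\pm1$. For $q_k$, this bound would lose a factor $1/\tau$. Instead, we integrate by parts:
\[
k\int_0^tq_k(s)(\xi-ks)\widehat\mu(\xi-ks)\,ds=\frac1T\left(q_k(t)\widehat\mu(\xi-kt)-\int_0^tq_k'(s)\widehat\mu(\xi-ks)\,ds\right).
\]
Then \eqref{LINEAR} follows from \eqref{SHIFT} and \eqref{SLOW}.

$\bullet$ In \eqref{GN}, let $(k',\xi')=(k-l,\xi-lt)$. We have $\tau|\xi-kt|=\tau|\xi'-k't|\leq\langle l,lt\rangle\langle k',\xi'\rangle$. Therefore
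\[
\tau|\xi-kt|A_1(t,k,\xi)\leq A_2(t,l,lt)A_2(t,k',\xi').
\]
Since $\lambda'\leq-b$, it results that
\[
\frac d{dt}{\cal N}_1(g^{\rm N})\leq\lambda'{\cal N}_2(g^{\rm N})+b\left({\cal N}_2(g^{\rm N})+{\cal N}_2(g^{\rm L})\right)\leq b\,{\cal N}_2(g^{\rm L}).
\]
With \eqref{LINEAR}, this gives ${\cal N}_1(g)\leq C(\eps+X)$ on $[0,t_*]$.

$\bullet$ The initial datum contributes at most $C\eps$ to $X$. In $\widehat g^{\rm N}_k(t,kt)$, the factor $\xi-ks$ equals $k(t-s)$. We apply Lemma \ref{ECHO} and, at fixed $s$, change the variable $t$ to $\xi=kt-ls$. The Jacobian absorbs the factor $|k|$, and we obtain
\[
X\leq C\eps+C\int_0^{t_*}b(s)\,{\cal N}_1(g)(s)\,ds\leq C\eps+Cb_0(\eps+X).
\]
For small $b_0$, we get $X\leq C\eps$. The Proposition follows from \eqref{BX} and the bound on ${\cal N}_1(g)$. \hfill $\Box$

\subsection{End of the proof}\label{S-END}
If $\eps\leq c\tau^2$ with $c$ small, Proposition \ref{BOOTSTRAP} improves the bound $\int_0^{t_*}b\leq b_0$ to $b_0/2$. By continuity, its conclusions hold for all $t_*$.

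To make this argument rigorous, expand $g=\sum_{i\geq1}g^{(i)}$ and $\rho_k=\sum_{i\geq1}\rho_k^{(i)}$ formally, in terms that are homogeneous of degree $i$ in $g^{\rm in}$. Equations \eqref{GL}--\eqref{VOLTERRA} determine these terms recursively. By induction, for every $\theta<1$, the function $e^{\theta(|k|+|\xi|)}\widehat g^{(i)}_k(t,\xi)$ is continuous, and bounded on finite time intervals. Fix $i_0$, and replace each of the quantities ${\cal N}_j$, $b$ and $X$ by the sum of the corresponding norms of the terms of degree $i\leq i_0$. These sums are finite, and $b$ is continuous in $t$ and Lipschitz in $\lambda\leq\frac12$, so that \eqref{RADIUS} is well posed. The linear estimates above hold degree by degree, and the quadratic ones only involve lower degrees. Hence Proposition \ref{BOOTSTRAP} and the continuity argument apply to these sums. Using $\lambda\geq\frac14$ and letting $i_0\to\infty$, we find that both series converge absolutely, with
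\begin{equation}
\sup_{t\geq0}\sum_k\int_\R e^{\langle k,\xi\rangle/4}|\widehat g_k(t,\xi)|\,d\xi\leq C\eps,\qquad\sum_{k\neq0}\int_0^{+\infty}e^{|k|(1+\tau t)/4}|\rho_k(t)|\,dt\leq C\frac\eps\tau.
\label{FINAL}
\end{equation}

The sums satisfy \eqref{GL} and \eqref{GN} for almost every $\xi$, and \eqref{VOLTERRA} for almost every $t$. By the first two equations, $f=\mu+g(t,x-tv,v)$ solves the transport equation with the force generated by $(\rho_k)$. This force is smooth in $x$ and integrable in time. Therefore $f$ is constant along characteristics, $(1+v^4)f$ is uniformly bounded, and $\widehat g$ is bounded and continuous. The identity $\widehat g=\widehat g^{\rm L}+\widehat g^{\rm N}$ then holds for every $\xi$. Comparing it at $\xi=kt$ with \eqref{VOLTERRA}, we see that the $\rho_k$ are the Fourier coefficients of the density of $f$. Thus $f$ is the solution of \eqref{VLASOV}.

By \eqref{FINAL}, the integrals in \eqref{GL} and \eqref{GN} converge in $L^1(\Z\times\R)$ as $t\to+\infty$. Hence $g(t)$ converges uniformly. Finally, $|\rho_k'|\leq C_f|k|$, where $C_f=\sup_t\iint|v|f\,dxdv$ is finite. This implies
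\[
|\rho_k(t)|^2\leq2C_f|k|\int_t^{+\infty}|\rho_k(s)|\,ds\leq CC_f\frac\eps\tau|k|\,e^{-|k|(1+\tau t)/4}.
\]
Taking square roots and summing over $k\neq0$ gives the decay of the density. The proof of Theorem \ref{THRESHOLD} is complete. \hfill $\Box$

\begin{thebibliography}{99}
\small
\bibitem{AR95} M. Antoni and S. Ruffo, {\em Clustering and relaxation in Hamiltonian long-range dynamics}, Phys. Rev. E {\bf 52} (1995), 2361.
\bibitem{BMM16} J. Bedrossian, N. Masmoudi and C. Mouhot, {\em Landau damping: paraproducts and Gevrey regularity}, Ann. PDE {\bf 2} (2016), 4.
\bibitem{CDR09} A. Campa, T. Dauxois and S. Ruffo, {\em Statistical mechanics and dynamics of solvable models with long-range interactions}, Phys. Rep. {\bf 480} (2009), 57.
\bibitem{FHR21} E. Faou, R. Horsin and F. Rousset, {\em On linear damping around inhomogeneous stationary states of the Vlasov-HMF model}, J. Dynam. Differential Equations {\bf 33} (2021), 1531.
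\bibitem{FR16} E. Faou and F. Rousset, {\em Landau damping in Sobolev spaces for the Vlasov-HMF model}, Arch. Ration. Mech. Anal. {\bf 219} (2016), 887.
\bibitem{FGG16} B. Fernandez, D. G\'erard-Varet and G. Giacomin, {\em Landau damping in the Kuramoto model}, Ann. Henri Poincar\'e {\bf 17} (2016), 1793.
\bibitem{GNR21} E. Grenier, T. Nguyen and I. Rodnianski, {\em Landau damping for analytic and Gevrey data}, Math. Res. Lett. {\bf 28} (2021), 1679.
\bibitem{GR99} Y. Guo and G. Rein, {\em Stable steady states in stellar dynamics}, Arch. Ration. Mech. Anal. {\bf 147} (1999), 225.
\bibitem{I97} M. B. Isichenko, {\em Nonlinear Landau damping in collisionless plasma and inviscid fluid}, Phys. Rev. Lett. {\bf 78} (1997), 2369.
\bibitem{IVR05} A. V. Ivanov, S. V. Vladimirov and P. A. Robinson, {\em Criticality in a Vlasov-Poisson system: a fermioniclike universality class}, Phys. Rev. E {\bf 71} (2005), 056406.
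\bibitem{LD98} C. Lancellotti and J. J. Dorning, {\em Critical initial states in collisionless plasmas}, Phys. Rev. Lett. {\bf 81} (1998), 5137.
\bibitem{LLM17} M. Lemou, A. M. Luz and F. M\'ehats, {\em Nonlinear stability criteria for the HMF model}, Arch. Ration. Mech. Anal. {\bf 224} (2017), 353.
\bibitem{LMR12} M. Lemou, F. M\'ehats and P. Rapha\"el, {\em Orbital stability of spherical galactic models}, Invent. Math. {\bf 187} (2012), 145.
\bibitem{LZ11} Z. Lin and C. Zeng, {\em Small BGK waves and nonlinear Landau damping}, Comm. Math. Phys. {\bf 306} (2011), 291.
\bibitem{M97} G. Manfredi, {\em Long-time behavior of nonlinear Landau damping}, Phys. Rev. Lett. {\bf 79} (1997), 2815.
\bibitem{MV11} C. Mouhot and C. Villani, {\em On Landau damping}, Acta Math. {\bf 207} (2011), 29.
\bibitem{OPY14} S. Ogawa, A. Patelli and Y. Y. Yamaguchi, {\em Non-mean-field critical exponent in a mean-field model: dynamics versus statistical mechanics}, Phys. Rev. E {\bf 89} (2014), 032131.
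\bibitem{OY12} S. Ogawa and Y. Y. Yamaguchi, {\em Linear response theory in the Vlasov equation for homogeneous and for inhomogeneous quasistationary states}, Phys. Rev. E {\bf 85} (2012), 061115.
\bibitem{OY14} S. Ogawa and Y. Y. Yamaguchi, {\em Nonlinear response for external field and perturbation in the Vlasov system}, Phys. Rev. E {\bf 89} (2014), 052114.
\bibitem{OY15} S. Ogawa and Y. Y. Yamaguchi, {\em Landau-like theory for universality of critical exponents in quasistationary states of isolated mean-field systems}, Phys. Rev. E {\bf 91} (2015), 062108.
\bibitem{O65} T. O'Neil, {\em Collisionless damping of nonlinear plasma oscillations}, Phys. Fluids {\bf 8} (1965), 2255.
\bibitem{PGNR12} A. Patelli, S. Gupta, C. Nardini and S. Ruffo, {\em Linear response theory for long-range interacting systems in quasistationary states}, Phys. Rev. E {\bf 85} (2012), 021133.
\bibitem{YB26} Y. Y. Yamaguchi and J. Barr\'e, {\em Critical scaling of finite-size fluctuations around marginal stability in long-range Hamiltonian systems}, arXiv:2603.17738 (2026).
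\end{thebibliography}

\end{document}
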